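\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{remark}[prop]{Remark}

\def\<{\langle}
\def\>{\rangle}
\def\p{\partial}
\def\Ric{{\rm Ric}}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\tw{\widetilde\omega}
\def\A{\mathcal{A}}
\def\e{\epsilon}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{K\"ahler-Ricci Flow with Degenerate Initial Class\\ and Arbitrary Initial Current}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In \cite{Z}, the weak K\"ahler-Ricci flow was started from a current with bounded potential in a nef class. Here the initial current is an arbitrary closed positive one. We determine the existence time, the singular set and the Lelong numbers of the flow. At each time the flow is a complete K\"ahler metric off its singular set, and it is the only solution with this property.
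\end{abstract}

\section{Motivation and Set-up}

One aim of the analytic minimal model program is to continue the K\"ahler-Ricci flow past its finite time singularities (\cite{CTZ}, \cite{ST}). Each restart is an initial value problem for a positive current, whose class may lie on the boundary of the K\"ahler cone. Z. Zhang \cite{Z} solved this problem when the potential is bounded and the class moves into the cone at once. A nef class need not contain such a current, or even one with zero Lelong numbers. So it is natural to ask what the flow does to an arbitrary current. It may then stay singular for a while, and it may die before cohomology forces it to. This note describes both effects exactly.

\vspace{0.1in}

Let $(X,\omega_X)$ be a closed connected K\"ahler manifold of dimension $n\ge1$, with a smooth volume form $\Omega$. Let $\omega$ and $\eta$ be smooth closed real $(1,1)$-forms. We study
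\begin{equation}\label{eq:krf}
\frac{\p\tw_t}{\p t}=-\Ric(\tw_t)+\eta,\qquad \tw_0=\omega+\ddb v,
\end{equation}
where $v\in PSH_\omega(X)$ is arbitrary. (Such a function is never identically $-\infty$.) The K\"ahler-Ricci flow is the case $\eta=0$, and then $e^{-t}\tw_{e^t-1}$ is the normalized flow used in \cite{Z}. Put $\chi=\eta-\Ric(\Omega)$ and $\omega_t=\omega+t\chi$. We keep only the cohomological assumption of \cite{Z}.

{\bf The class $[\omega_t]$ is K\"ahler for $0<t<T$, where $T\in(0,\infty]$.}

Thus $[\omega]$ is nef, and it may have zero volume. With $\tw_t=\omega_t+\ddb u_t$, the equation for the potential is
\begin{equation}\label{eq:skrf}
\frac{\p u}{\p t}=\log\frac{(\omega_t+\ddb u)^n}{\Omega},\qquad u_0=v.
\end{equation}

For a measurable function $f$, set
$$\Lambda(f)=\inf\Big\{s>0:\int_Xe^{f/s}\,\Omega<\infty\Big\}.$$
This quantity is monotone, positively homogeneous and unaffected by bounded terms. It is subadditive by H\"older's inequality. For quasi-psh $\psi$, the number $\lambda(\psi)=\Lambda(-\psi)$ is the Arnold multiplicity, which is finite by Skoda's theorem. We write $\lambda(\psi,x)$ for its local version at $x$, and $\nu(\psi,x)$ for the Lelong number. The following objects are defined without reference to the flow:
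\begin{align*}
\A_t&=\{\psi\in PSH_{\omega_t}(X):\ \Lambda(\psi-v)<t\},\\
T^*&=\sup\{t\in(0,T):\ \A_t\neq\emptyset\}\qquad(\sup\emptyset=0),\\
Z_t&=\{x\in X:\ \nu(\psi,x)>0\text{ for all }\psi\in\A_t\}.
\end{align*}

A {\bf complete solution} on $(0,T')$, where $0<T'\le T$, is a family $w_t\in PSH_{\omega_t}(X)$, together with proper analytic subsets $Y_t\subset X$, such that:
\begin{itemize}
\item $w_t\to v$ in $L^1$ as $t\to0^+$;
\item for each $t$, we have $Y_\tau\subset Y_t$ for all $\tau$ near $t$, and $w$ is a smooth solution of the equation in (\ref{eq:skrf}) on the open set $\{(x,t):x\notin Y_t\}$;
\item $\omega_t+\ddb w_t$ is a complete K\"ahler metric on $X\setminus Y_t$.
\end{itemize}
No curvature bound and no asymptotic behavior along $Y_t$ is required.

\begin{theorem}\label{th:main}
In the above setting, let $u$ be the weak flow given by the approximation construction below.
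\begin{enumerate}
\item[(1)] We have $u_t\in PSH_{\omega_t}(X)$ for $0<t<T^*$, and $u_t\equiv-\infty$ for $T^*<t<T$. If $T^*>0$, then $u_t\to v$ in $L^1$ as $t\to0^+$.
\item[(2)] For $0<t<T^*$, the set $Z_t$ is a proper analytic subset, and $Z_\tau\subset Z_t$ for $\tau$ near $t$. On $\{(x,t):0<t<T^*,\ x\notin Z_t\}$, the function $u$ is smooth and $\tw_t$ is a K\"ahler solution of (\ref{eq:krf}).
\item[(3)] For $0<t<T^*$ and every $x\in X$,
$$\nu(u_t,x)=\inf_{\psi\in\A_t}\nu(\psi,x),\qquad\lambda(u_t,x)=\inf_{\psi\in\A_t}\lambda(\psi,x).$$
\end{enumerate}
If $\eta\ge0$, and in particular for the K\"ahler-Ricci flow, the following also hold.
\begin{enumerate}
\item[(4)] For every $t\in(0,T^*)$, the metric $\tw_t$ is complete on $X\setminus Z_t$.
\item[(5)] If $w$ is a complete solution on $(0,T')$, then $T'\le T^*$ and $w=u$.
\end{enumerate}
\end{theorem}

If $\lambda(v)<t<T$, then $\A_t$ contains smooth functions, so $T^*=T$ and $Z_t=\emptyset$. The case $\lambda(v)=0$ is that of zero Lelong numbers. It contains the main theorem of \cite{Z}, and was studied for nef classes by Guedj and Zeriahi \cite[Theorem 7.1]{GZ} and T\^o \cite[Theorem 5.1]{To}. For a K\"ahler initial class and $\lambda(v)<T$, Di Nezza and Lu \cite{DL} proved smoothness outside some analytic set; see also \cite{Da}.

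The closest works are those of Di Nezza, Guedj and Lu (\cite{DGL1}, \cite{DGL2}), where $\omega$ is K\"ahler and $\eta=\Ric(\Omega)$. They bound $\lambda(u_t,x)$ from both sides. They conjecture that it equals $\max(\lambda(v,x)-t,0)$, and that the flow is complete off $\{\lambda(v,\cdot)\ge t\}$. They prove completeness for $n=1$, for simple normal crossing divisors with ample components, for an isolated homogeneous singularity, and, for short time, for analytic singularities under a positivity condition on a log resolution. Qin \cite{Q} disproved the formula. He also found the correct short time values for purely divisorial simple normal crossing data, under a semipositivity assumption.

Part (3) is the formula valid for all data and all times. Part (4) proves completeness for all data, with $Z_t$ in place of the conjectured set, and it shows that $Z_t$ cannot be made smaller in (2). For the twisted equation of \cite{DGL2}, parts (1)--(3) always apply, while (4) and (5) need $\Ric(\Omega)\ge0$. We do not prove (4) or (5) without the sign condition on $\eta$. These two parts are a higher dimensional counterpart, for Zariski open sets, of the theory of instantaneously complete flows on surfaces due to Giesen and Topping (\cite{GT}, \cite{Top}). For instantaneously complete flows on a fixed open complex manifold, see also \cite{Ga} and \cite{HP}.

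\vspace{0.1in}

The {\bf approximation construction} is that of \cite{Z}. Take $1\ge\e_j\searrow0$. The class $[\omega+\e_j\omega_X]$ is K\"ahler, so \cite{BK} and a diagonal argument give smooth $v_j\searrow v$ with $\omega+\e_j\omega_X+\ddb v_j>0$. By \cite{TZ}, the problem
\begin{equation}\label{eq:approx}
\frac{\p u^j}{\p t}=\log\frac{(\omega_t+\e_j\omega_X+\ddb u^j)^n}{\Omega},\qquad u^j_0=v_j
\end{equation}
has a smooth solution on $X\times[0,T)$. By the maximum principle, $u^j$ decreases in $j$, and we set $u=\lim u^j$.

The limit does not depend on the choices. Let $(\e'_k,v'_k)$ be another choice, and fix $j$ and $\delta>0$. For large $k$ we have $\e'_k\le\e_j$, and $v'_k\le v_j+\delta$ by Dini's theorem. So the other limit is at most $u^j+\delta$, hence at most $u$, and the roles can be exchanged.

\begin{remark}
One can have $T^*<T$, and even $T^*=0$. Take $\eta=0$ and $X=\mathbb{CP}^1\times\Sigma$, with $\Sigma$ a curve of genus at least $2$. Let $\tw_0$ be the pull-back of the measure $2\pi(m\delta_0+\mu)$ on $\mathbb{CP}^1$, where $m>0$ and $\mu\ge0$ is smooth of mass $m'$. The class of $\tw_0$ is nef with zero volume, and $T=(m+m')/2$. An element of $\A_t$ must contain $\log|z|^2$ with coefficient greater than $m-t$ along $\{0\}\times\Sigma$, and the largest coefficient allowed by $[\omega_t]$ is $m+m'-2t$. Hence $T^*=\min(m',T)$.
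\end{remark}

\section{Local Estimates away from the Singular Set}

In this section $\eta$ is arbitrary, and we prove (1)--(3). The running time variable is $\tau$, and a dot is the time derivative. For the solution under discussion, $\<\tw_\tau,\alpha\>$ is the trace of $\alpha$, $\Delta f=\<\tw_\tau,\ddb f\>$, and $\Box=\p_\tau-\Delta$. For a proper analytic set $Y$, we fix a quasi-psh function $\rho_Y\le0$ which is smooth off $Y$ and equals $-\infty$ on $Y$.

{\bf Note:} $C$ denotes a positive constant which may change from line to line. It never depends on $j$.

\vspace{0.1in}

Differentiating (\ref{eq:approx}) twice in time gives
\begin{equation}\label{eq:ddot}
\Box\ddot u^j=-|\Ric-\eta|^2\le-\frac1n(\ddot u^j)^2 .
\end{equation}
So $\ddot u^j\le n/\tau$, which means that $u^j_\tau-n(\tau\log\tau-\tau)$ is concave in $\tau$ (see \cite{DGL1}). In particular, for $0<\e<1$,
\begin{equation}\label{eq:concave}
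u^j_\tau-\tau\dot u^j_\tau+n\tau\ge v_j,\qquad
u^j_{\e t}\ge(1-\e)v_j+\e u^j_t+n\e t\log\e .
\end{equation}
Next, $\int_Xe^{\dot u^j}\Omega$ is a cohomological volume. For $0\le a<t$ with $t$ bounded, Jensen's inequality in time gives
\begin{equation}\label{eq:jensen}
\int_Xe^{(u^j_t-u^j_a)/(t-a)}\Omega\le\frac1{t-a}\int_a^t\int_Xe^{\dot u^j_\tau}\Omega\,d\tau\le C.
\end{equation}
By Fatou's lemma,
\begin{equation}\label{eq:lc}
\int_Xe^{(u_t-v)/t}\Omega\le C,\qquad\text{so}\quad\Lambda(u_t-v)\le t.
\end{equation}
This explains the definition of $\A_t$. Integral constraints of this kind also define Tsuji's supercanonical metrics; see \cite{BD}.

\subsection{Barriers}

A {\bf barrier} at time $t$ is a function $\psi\in\A_t$ which is smooth off a proper analytic set $Z(\psi)$, equals $-\infty$ on $Z(\psi)$, and satisfies $\omega_t+\ddb\psi\ge c\,\omega_X$ for some $c>0$. It is then a barrier at all nearby times.

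We use Demailly's approximation theorem (\cite[Section 3]{De}, \cite[Section 2.2]{DPS}) in the following form. Suppose $\theta+\ddb\psi\ge0$ with $\theta$ smooth. Then there are quasi-psh $\psi_m\ge\psi-C_m$ with $\theta+\ddb\psi_m\ge-\delta_m\omega_X$ and $\delta_m\to0$. Each $\psi_m$ is smooth off its poles, and is locally $\frac1m\log\sum_l|f_l|^2+O(1)$ for finitely many holomorphic $f_l$ with $|f_l|^2e^{-m\psi}\in L^1_{loc}$. In particular $\Lambda(\psi_m-\psi)\le1/m$.

Let $\psi\in\A_t$, and take a smooth $\beta$ with $\omega_t+\ddb\beta>0$. For small $\e>0$,
$$\Lambda\big((1-\e)\psi+\e\beta-v\big)\le\Lambda(\psi-v)+\e\lambda(\psi)<t .$$
Applying the approximation to $(1-\e)\psi+\e\beta$ with $m$ large, we get a barrier $\psi'\ge\psi-C$. Its poles are logarithmic, so $Z(\psi')\subset\{\nu(\psi,\cdot)>0\}$.

The regularized maximum of two barriers $\psi_1,\psi_2$ is a barrier with polar set $Z(\psi_1)\cap Z(\psi_2)$. Decreasing sequences of analytic subsets of $X$ are stationary, so some barrier has the smallest polar set. This set contains $Z_t$ by definition, and it is contained in $Z_t$ by the last paragraph. We have proved the following.

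\begin{prop}\label{prop:barrier}
Suppose $\A_t\ne\emptyset$. Every element of $\A_t$ lies below a barrier, and there is a barrier $\psi$ with $Z(\psi)=Z_t$. Hence $Z_t$ is a proper analytic set, and $Z_\tau\subset Z_t$ for $\tau$ near $t$.
\end{prop}

\subsection{Lower Bound for the Potential}\label{sub:lower}

Fix a compact interval $I\subset(0,T)$ and constants $0<c<\min I$ and $B>0$. Let $t\in I$. Let $\psi$ be quasi-psh and smooth off a proper analytic set $Z$, with
\begin{equation}\label{eq:hyp}
\omega_t+\ddb\psi\ge c\,\omega_X,\qquad\int_Xe^{(\psi-v)/(t-c)}\Omega\le B.
\end{equation}
We bound $\psi-u^j_t$ from above, with constants independent of $t$ and $\psi$. After halving $c$ and enlarging $B$, we may replace $\psi$ by $\psi+\delta\rho_Z$ and let $\delta\to0$ at the end. So we assume $\psi=-\infty$ on $Z$, and then $e^\psi$ is continuous.

Fix $\delta_0\in(0,c/2]$ with $\delta_0\chi\le\frac c2\omega_X$, and put $a=t-\delta_0$. Then $\omega_\tau+\ddb\psi\ge\frac c2\omega_X$ for $\tau\in[a,t]$. Choose a smooth $f$ with
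$$1+e^{(\psi-v_j)/a}\le f\le2+e^{(\psi-v_j)/a}.$$
Since $v_j\ge v$ and $a\ge t-c/2$, the function $f$ is bounded in $L^p$ for $p=1+c/(2\max I)$. By Yau's theorem and Ko\l odziej's $L^\infty$-estimate \cite{Ko}, there are a smooth $\xi$ and a constant $\kappa$ with
$$(\omega_X+\ddb\xi)^n=\kappa f\Omega,\qquad-C\le\xi\le0,\qquad C^{-1}\le\kappa\le C .$$

Put $H=\psi+\frac c2\xi-u^j$ and $y=\log f-\dot u^j$. Off $Z$, the arithmetic-geometric mean inequality and $f\ge1$ give
$$\Box H\le-\dot u^j+n-\frac c2\<\tw_\tau,\omega_X+\ddb\xi\>\le y+n-C^{-1}e^{y/n}.$$
From (\ref{eq:concave}) we use only the weaker inequality
\begin{equation}\label{eq:weak}
u^j_\tau-\tau\dot u^j_\tau+n\tau\ge v_j-1 .
\end{equation}
Since $\log f\ge\max(\psi-v_j,0)/a\ge(\psi-v_j)/\tau$, it yields $y\ge(H-1)/\tau-n$. So there is a constant $C_1>0$ such that
\begin{equation}\label{eq:riccati}
\Box H\le-H^2\quad\text{wherever }H\ge C_1,\ \tau\in[a,t].
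\end{equation}
As $H\to-\infty$ along $Z$, the maximum principle gives $H\le C_1+1/(\tau-a)$. Taking $\tau=t$ and $j\to\infty$, we obtain the following.

\begin{prop}\label{prop:lower}
If $t\in I$, and $\psi$ is smooth off a proper analytic set and satisfies (\ref{eq:hyp}), then $u_t\ge\psi-C(I,c,B)$.
\end{prop}

\subsection{Existence Time and Lelong Numbers}

By the two propositions, every $\psi\in\A_t$ satisfies $\psi\le u_t+C_\psi$. In particular $u_t\not\equiv-\infty$ if $\A_t\ne\emptyset$.

Conversely, suppose $u_t\not\equiv-\infty$ and let $0<\tau<t$. We claim that $\A_\tau\ne\emptyset$. Adding $\ddb\beta$ to $\omega$ and subtracting a smooth $\beta$ from all potentials changes nothing, so we may assume $\omega_\tau>0$. By (\ref{eq:concave}), $u_\tau\not\equiv-\infty$. Concavity in time also gives
$$\dot u^j_\tau\ge\frac{u^j_t-u^j_\tau}{t-\tau}-C\ge\frac{u_t}{t-\tau}-C=:\log g .$$
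So the Monge-Amp\`ere measure of $\max(u^j_\tau,-k)$ is at least $\mathbf 1_{\{u_\tau>-k\}}\,g\,\Omega$. This passes to the limit in $j$, by the Bedford-Taylor continuity theorem for bounded decreasing sequences. Hence $u_\tau$ has positive non-pluripolar mass.

By \cite[Proposition 3.6]{DX}, a potential of positive non-pluripolar mass dominates the potential of a K\"ahler current in the same class. So there is $\psi\le u_\tau$ with $\omega_\tau+\ddb\psi\ge c\,\omega_X$ for some $c>0$. For small $\e>0$, the function $\psi+\e v$ is $\omega_\tau$-psh, and
$$\psi+\e v-v\le(1-\e)(u_\tau-v)+C.$$
By (\ref{eq:lc}), $\psi+\e v\in\A_\tau$, which proves the claim.

It follows that $\A_t\neq\emptyset$ and $u_t\not\equiv-\infty$ for $t<T^*$, while $u_t\equiv-\infty$ for $t>T^*$. For fixed $t<T^*$, (\ref{eq:concave}) gives
$$(1-\e)v+\e u_t+n\e t\log\e\le u_{\e t}\le u^j_{\e t}.$$
Letting $\e\to0$ and then $j\to\infty$ proves the $L^1$ convergence to $v$. This finishes (1).

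For (3), let $\psi\in\A_t$. Since $\psi\le u_t+C_\psi$, the invariants of $u_t$ are at most those of $\psi$. On the other hand, $(1-\e)u_t+\e\psi\in\A_t$ by (\ref{eq:lc}). Both $\nu(\cdot,x)$ and $\lambda(\cdot,x)$ are homogeneous and subadditive, so letting $\e\to0$ gives equality.

\subsection{Smoothness}\label{sub:smooth}

Fix $t\in(0,T^*)$ and normalize $\omega_t>0$ as above. Fix a barrier $\psi\le-1$ with $Z(\psi)=Z_t=:Z$. Let $[a,b]\subset(0,T^*)$ be a short interval with $a<t\le b$ and $b-a\le1$, on which $\psi$ remains a barrier and
$$\omega_\tau\ge c\,\omega_X,\qquad\omega_\tau+\ddb\psi\ge c\,\omega_X .$$
Call $\varphi$ a {\bf controlled solution} if it is a smooth solution on $X\times[a,b]$ of the equation in (\ref{eq:approx}) for some $j$, with any initial value, and
$$\psi-C_0\le\varphi\le C_0 .$$
Here $C_0$ is a fixed constant. By Proposition \ref{prop:lower}, it can be chosen so that all the $u^j$ are controlled. The constants below are uniform over controlled solutions.

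Let $\tw_\tau$ be the metrics of $\varphi$. Let $P_{s,\tau}f$ be the solution at time $\tau$ of the heat equation $\Box=0$ with value $f$ at time $s$. Fix $s\in[a,b)$ and put
$$h=P_{s,\tau}|\psi|\ge1 .$$
This function is smooth on all of $X\times(s,b]$. We run the usual Schwarz lemma argument (as in \cite{ST}), but state the result in terms of $h$ rather than $|\psi|$. The difference matters in Section 3.

Let $q=\<\tw_\tau,\omega_X\>$. The arithmetic-geometric mean inequality gives $\dot\varphi\ge-n\log q-C$, so
\begin{equation}\label{eq:boxphi}
\Box\varphi\ge\dot\varphi-n+\<\tw_\tau,\omega_\tau\>\ge\frac c2q-C.
\end{equation}
Fix $\kappa>1$ with $\omega_\tau+\kappa\ddb\psi\ge\frac c2\omega_X$. In the same way, $\Box(\varphi-\kappa\psi)\ge-C$ off $Z$. This function tends to $+\infty$ along $Z$. Comparing it with $P_{s,\tau}\min(\varphi_s-\kappa\psi,k)$ and letting $k\to\infty$ gives
$$(\kappa-1)h-C_0\le P_{s,\tau}(\varphi_s-\kappa\psi)\le\varphi_\tau-\kappa\psi+C .$$
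Hence $h\le C|\psi|$.

The parabolic Schwarz inequality reads $\Box\log q\le Cq$. The form $\eta$ contributes at most $Cq$ to it, because $\eta\ge-C\omega_X$. Together with (\ref{eq:boxphi}) and $\Box\dot\varphi=\<\tw_\tau,\chi\>$, this gives, for a large constant $A$,
\begin{align*}
\Box\big((\tau-s)\log q-A\varphi\big)&\le C,\\
\Box\big((\tau-s)\dot\varphi-\varphi\big)&=n-\<\tw_\tau,\omega_s+\e_j\omega_X\>\le n .
\end{align*}
Since $P_{s,\tau}(-\varphi_s)\le h+C_0$ and $\varphi\le C_0$, these two inequalities and (\ref{eq:boxphi}) show that $(\tau-s)\log q$, $(\tau-s)\dot\varphi$ and $-\varphi$ are all at most $Ch$. Finally $q^{-1}\omega_X\le\tw_\tau\le Cq^{n-1}e^{\dot\varphi}\omega_X$. We have proved the following.

\begin{prop}\label{prop:h}
For every controlled solution, we have on $X\times(s,b]$
$$h\le C|\psi|,\qquad\varphi\ge-Ch,\qquad e^{-Ch/(\tau-s)}\omega_X\le\tw_\tau\le e^{Ch/(\tau-s)}\omega_X .$$
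\end{prop}

Take $s=a$. On compact subsets of $(X\setminus Z)\times(a,b]$, the potentials are uniformly bounded and the metrics are uniformly equivalent to $\omega_X$. The interior parabolic Evans-Krylov and Schauder estimates (see \cite{BG}) then bound all derivatives of controlled solutions on such sets. Applying this to $u^j$, with $b>t$, finishes the proof of (2).

\section{Uniform Estimates up to the Singular Set}

From now on $\eta\ge0$. We keep the setting of Subsection \ref{sub:smooth}, with $b=t$, and put
$$s=a+\tfrac13(b-a),\qquad s_1=a+\tfrac23(b-a).$$
Fix $x_0\notin Z$ and $D\ge1$. Constants may now depend on $x_0$ and $D$. Let $\varphi$ be a controlled solution and $\mu_\tau=\tw_\tau^n$. Let $r(x,\tau)$ be the distance from $x_0$ to $x$ at time $\tau$, with the Riemannian metric scaled so that its Laplacian is $\Delta$. The goal is to bound $h$ where $r\le D$, without knowing in advance that this region stays away from $Z$.

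The sign of $\eta$ is used through two facts. The first is the Bochner inequality
\begin{equation}\label{eq:bochner}
\Box|\nabla f|^2\le-|\ddb f|^2+2\,{\rm Re}\<\nabla\Box f,\nabla f\>.
\end{equation}
The second is Perelman's distance estimate \cite[Lemma 8.3(a)]{Pe}: if $\Ric$ is bounded above on a ball of fixed radius about $x_0$, then
\begin{equation}\label{eq:dist}
\Box r\ge-C\quad\text{where }r\ge1.
\end{equation}
This holds in the sense of smooth upper support functions, which is enough for the maximum principle. Its proof uses only $\p_\tau g\ge-2\Ric$ for the Riemannian metric $g$. The geometry near $x_0$ is uniformly bounded by Section 2, so (\ref{eq:dist}) holds uniformly for $\tau\in[s,b]$.

\subsection{Heat Kernel near the Singular Set}

Fix $(x,\tau)$ with $\tau\in[s_1,b]$ and $r(x,\tau)\le D+1$. For $s\le\sigma<\tau$, define the probability measure $\pi_\sigma=K_\sigma\mu_\sigma$ by $P_{\sigma,\tau}f(x)=\int f\,d\pi_\sigma$. We show that it gives little mass to the region where $|\psi|$ is large.

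\vspace{0.1in}

We start with Q. Zhang's gradient estimate \cite{Zq}. Let $0<f\le1$ be smooth, $F=-\log P_{s,\sigma}f$, and $G=(\sigma-s)|\nabla F|^2-F$. Then $\Box F=-|\nabla F|^2$, and (\ref{eq:bochner}) gives $\Box G\le-2\,{\rm Re}\<\nabla G,\nabla F\>$. So $G\le0$, and $\sqrt F$ is uniformly Lipschitz at time $\tau$. Thus $F(x_0,\tau)\le2F(x,\tau)+C$, that is,
\begin{equation}\label{eq:harnack}
P_{s,\tau}f(x)\le C\big(P_{s,\tau}f(x_0)\big)^{1/2}.
\end{equation}
By approximation this holds for all measurable $f$ with $0\le f\le1$.

We have $\p_\sigma\mu_\sigma=\ddot\varphi\,\mu_\sigma$, and $\ddot\varphi\le n/(s-a)$ on $[s,b]$ by (\ref{eq:ddot}). Therefore
\begin{equation}\label{eq:L1}
\|P_{\sigma,\sigma'}f\|_{L^1(\mu_{\sigma'})}\le C\|f\|_{L^1(\mu_\sigma)},\qquad s\le\sigma\le\sigma'\le b.
\end{equation}
Near $x_0$ the operator $\Box$ is uniformly parabolic with uniformly smooth coefficients. The local $L^1$ to $L^\infty$ estimate and (\ref{eq:L1}) give $P_{s,\tau}f(x_0)\le C\int f\,d\mu_s$ for $f\ge0$. Applying (\ref{eq:harnack}) to the indicator function of $\{K_s>A\}$, we get for all $A>0$
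$$\pi_s(K_s>A)\le C\mu_s(K_s>A)^{1/2}\le CA^{-1/2}.$$
Hence $\int\log K_s\,d\pi_s\le C$.

\vspace{0.1in}

Perelman's monotonicity \cite[Section 1]{Pe} carries this bound to later times. (For $\eta=0$, the result is a lower bound for the pointed Nash entropy at bounded distance, as in \cite{Ba}.) We recall the computation, to include $\eta$. Put $S=\<\tw_\sigma,\Ric-\eta\>=-\ddot\varphi$, $f=-\log K_\sigma$ and $E=2\Delta f-|\nabla f|^2+S$. For any smooth $g$ we have $\frac d{d\sigma}\int g\,d\pi_\sigma=\int\Box g\,d\pi_\sigma$, and the conjugate heat equation for $K$ says $\Box f=-E$. So
$$\mathcal F(\sigma):=\frac d{d\sigma}\int\log K_\sigma\,d\pi_\sigma=\int E\,d\pi_\sigma=\int(S+\Delta f)\,d\pi_\sigma .$$
From $\Box S=|\Ric-\eta|^2$, $\Box\Delta f=\Delta\Box f+\<\Ric-\eta,\ddb f\>$ and (\ref{eq:bochner}),
$$\Box E\ge|\Ric-\eta+\ddb f|^2-2\Delta E+2\,{\rm Re}\<\nabla E,\nabla f\>.$$
The last two terms cancel after integration against $\pi_\sigma$. Hence $\mathcal F'\ge\mathcal F^2/n$. Since $\mathcal F$ is finite on $[s,\tau)$, this forces $\mathcal F\le n/(\tau-\sigma)$. Integrating, and using $K\log K\ge-1$ and $\mu_\sigma(X)\le C$, we get
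\begin{equation}\label{eq:entropy}
\int\log^+K_\sigma\,d\pi_\sigma\le C+n\log\frac1{\tau-\sigma}.
\end{equation}

\vspace{0.1in}

Now we use that $\psi$ is quasi-psh. Fix a smooth $\gamma:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-\frac12,\infty)$. For $L\ge2$, the function $\zeta=\gamma(\psi/L)$ is smooth on $X$. Write $\gamma=\gamma_1-\gamma_2$, where each $\gamma_i$ is smooth, convex, constant near $-\infty$, and of bounded slope. Then $\ddb\gamma_i(\psi/L)\ge-CL^{-1}\omega_X$. A Laplacian has integral zero, so
$$\int|\Delta\zeta|\,d\mu_\sigma\le\frac CL\int_X\omega_X\wedge\tw_\sigma^{n-1}\le\frac CL .$$
Duhamel's formula and (\ref{eq:L1}) give $\|P_{s,\sigma}\zeta-\zeta\|_{L^1(\mu_\sigma)}\le C/L$.

Split $\{|\psi|\ge L\}$ into the part $E_1$ where $P_{s,\sigma}\zeta\ge\frac12$ and the rest $E_2$. Since $\zeta\le2|\psi|/L$ and $h(x_0,\tau)\le C$, (\ref{eq:harnack}) gives
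$$\pi_\sigma(E_1)\le2P_{s,\tau}\zeta(x)\le CL^{-1/2}.$$
On $E_2$ we have $\zeta-P_{s,\sigma}\zeta\ge\frac12$, so $\mu_\sigma(E_2)\le C/L$. Hence
$$\pi_\sigma(E_2)\le L^{1/2}\mu_\sigma(E_2)+\pi_\sigma(K_\sigma>L^{1/2})\le CL^{-1/2}+\frac2{\log L}\int\log^+K_\sigma\,d\pi_\sigma .$$
With (\ref{eq:entropy}), we obtain the following.

\begin{prop}\label{prop:tail}
If $\tau\in[s_1,b]$, $r(x,\tau)\le D+1$, $s\le\sigma<\tau$ and $L\ge2$, then
$$\pi_\sigma(|\psi|\ge L)\cdot\log L\le C+2n\log\frac1{\tau-\sigma}.$$
\end{prop}

\subsection{Metric Bound at Bounded Distance}

We now bound $h$ by a point-picking argument. Let $N=64n$. On the compact set $\{r\le D+1,\ s_1\le\tau\le b\}$, put
$$\ell=\min\big(D+1-r,\sqrt{\tau-s_1}\big)\le1 .$$
Let $(x,\tau)$ be a maximum point of $\ell^Nh$. Write
$$M=h(x,\tau),\quad\ell_0=\ell(x,\tau)>0,\quad d=\ell_0/N,\quad r_0=\max(r(x,\tau),1).$$
On the set $Q=\{(y,\sigma):\tau-d^2\le\sigma\le\tau,\ r(y,\sigma)\le r_0+d\}$ we have $\ell\ge\ell_0-d$. So $h\le(1-1/N)^{-N}M\le4M$ on $Q$.

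Let $\Phi$ be a fixed smooth nondecreasing function of $(r-r_0)/d$, equal to $0$ for $r\le r_0$ and to $1$ for $r\ge r_0+d$. By (\ref{eq:dist}), $\Box\Phi\ge-C_2d^{-2}$ for some $C_2\ge1$. Put $\sigma=\tau-d^2/(16C_2)$. On the part of $Q$ with time $\sigma'\ge\sigma$, the maximum principle gives
$$h\le P_{\sigma,\sigma'}\min(h_\sigma,4M)+4M\big(\Phi+C_2d^{-2}(\sigma'-\sigma)\big).$$
Indeed, the right side is a supersolution, and the inequality holds where $\sigma'=\sigma$ and where $r=r_0+d$. At $(x,\tau)$ it yields
$$M\le\frac M2+4M\,\pi_\sigma\Big(h_\sigma>\frac M2\Big)+\frac M4 .$$
So $\pi_\sigma(h_\sigma>M/2)\ge\frac1{16}$. Since $h\le C|\psi|$, there is $C_3$ with $\pi_\sigma(|\psi|\ge M/C_3)\ge\frac1{16}$. Either $M\le2C_3$, or Proposition \ref{prop:tail} gives
$$\log M\le C+32n\log\frac1{\tau-\sigma}\le C+64n\log\frac1{\ell_0}.$$
In both cases $\ell_0^NM\le C$. At time $b$ we have $\ell=\sqrt{b-s_1}$ on $\{r\le D\}$, so $h\le C$ there. Proposition \ref{prop:h} now gives the following.

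\begin{prop}\label{prop:ball}
For each $D\ge1$ there is a constant $C(D)$ such that every controlled solution satisfies, on $\{r(\cdot,b)\le D\}$,
$$\varphi_b\ge-C(D),\qquad C(D)^{-1}\omega_X\le\tw_b\le C(D)\omega_X .$$
\end{prop}

\subsection{Completeness}

We have not shown that $u_b=-\infty$ on $Z$. For this reason we apply Proposition \ref{prop:ball} to slightly more singular flows than the $u^j$.

Subtracting a constant, assume $\psi\le u_a$. Let $\psi_j$ be the regularized maximum of $\psi$ and $-j$. These functions are smooth, decrease to $\psi$, and satisfy $\omega_\tau+\ddb\psi_j\ge c\,\omega_X$. For $0<\e<1$, let $\varphi^{j,\e}$ solve the equation in (\ref{eq:approx}) on $[a,b]$, with initial value $(1-\e)u^j_a+\e\psi_j$.

By concavity of $\log\det$, the function $(1-\e)u^j+\e(\psi_j-C(\tau-a))$ is a subsolution. Hence all the $\varphi^{j,\e}$ are controlled, with one constant $C_0$. As $j\to\infty$, they decrease to a limit $\varphi^\e$. Their initial values decrease to $\varphi^\e_a=(1-\e)u_a+\e\psi\le u_a$, so the argument with Dini's theorem in Section 1 gives $\varphi^\e\le u$. Thus
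\begin{equation}\label{eq:squeeze}
(1-\e)u_b+\e(\psi-C)\le\varphi^\e_b\le u_b .
\end{equation}

The inequality (\ref{eq:jensen}) also holds for $\varphi^{j,\e}$, so $\Lambda(\varphi^\e_b-\varphi^\e_a)\le b-a$. Since $\psi\in\A_a$, (\ref{eq:lc}) gives
$$\Lambda(\varphi^\e_b-v)\le(b-a)+(1-\e)a+\e\Lambda(\psi-v)<b .$$
So $\varphi_b^\e\in\A_b$. By the definition of $Z=Z_b$, we conclude that $\varphi^\e_b=-\infty$ on $Z$.

By Dini's theorem and (\ref{eq:squeeze}), we can choose $j(k)\ge k$ so that $\varphi^k=\varphi^{j(k),1/k}$ satisfies
$$\varphi^k_b\le-k\ \text{ on }Z,\qquad\varphi^k_b\to u_b\ \text{ in }L^1.$$
Let $\tw^k$ be the metric of $\varphi^k$ at time $b$. By the estimates for controlled solutions, $\tw^k$ converges to $\omega_b+\ddb u_b$ in $C^\infty_{loc}(X\setminus Z)$.

Fix $D\ge1$ and let $k>C(D+1)$. By Proposition \ref{prop:ball}, the $\tw^k$-ball of radius $D+1$ about $x_0$ misses $Z$, and $\tw^k\le C(D+1)\omega_X$ on it. Any path from the ball of radius $D$ to $Z$ has $\tw^k$-length at least $1$ inside the larger ball. So the ball of radius $D$ lies in the compact set
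$$X_D=\{x:{\rm dist}_{\omega_X}(x,Z)\ge C(D+1)^{-1/2}\},$$
which does not depend on $k$.

Now take a path in $X\setminus Z$ which starts at $x_0$ and has length less than $D$ for the limit metric. It has $\tw^k$-length less than $D$ for large $k$, so it stays in $X_D$. Bounded sets for the limit metric are therefore relatively compact in $X\setminus Z$. This proves (4).

\section{Uniqueness among Complete Solutions}

It remains to prove (5). Let $w$ be a complete solution on $(0,T')$. For a compact interval $I\subset(0,T')$, the set $Y_I=\bigcup_{\tau\in I}Y_\tau$ reduces to a finite union, so it is a proper analytic set. Also $w$ is bounded above on $X\times I$, because the supremum of an $\omega_\tau$-psh function is controlled by its mean over a fixed ball.

\subsection{Upper Bound}

Fix $j$. For small $\delta>0$, the function $w+\delta\rho_{Y_I}$ is a subsolution of (\ref{eq:approx}) on $(X\setminus Y_I)\times I$, and it tends to $-\infty$ along $Y_I$. Applying the maximum principle and letting $\delta\to0$, we see that $\sup_X(w_\tau-u^j_\tau)$ is nonincreasing in $\tau$. By Hartogs' lemma, its limit as $\tau\to0^+$ is $\sup_X(v-v_j)\le0$. Hence $w\le u$, and $T'\le T^*$ by (1).

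\subsection{Lower Bound}

Here $\Box$ and $r$ refer to the metrics of $w$. We localize in the manner of B.-L. Chen \cite{Ch}. Let $[a,b]\subset(0,T')$ and $x_0\notin Y_{[a,b]}$. The set
$$Q_D=\{(x,\tau):a\le\tau\le b,\ x\notin Y_\tau,\ r(x,\tau)\le D\}$$
is compact. Indeed, the closed ball of radius $D+1$ at a given time is compact by completeness, and it contains the balls of radius $D$ at all nearby times. The estimate (\ref{eq:dist}) holds, with a constant depending on $w$ but not on $D$.

Suppose $H:Q_D\to[-\infty,\infty)$ is continuous and smooth where finite, and that $\Box H\le-H^2$ where $H>0$. Let $\Phi$ be a standard nonincreasing cutoff of $r/D$, equal to $1$ on $Q_{D/2}$ and supported in $Q_D$. For $D\ge2$, (\ref{eq:dist}) gives $\Box\Phi+2|\nabla\Phi|^2/\Phi\le C/D$. At a positive maximum of $(\tau-a)\Phi H$, we therefore have
$$0\le\Phi H+(\tau-a)\big(-\Phi H^2+CH/D\big).$$
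Consequently
\begin{equation}\label{eq:local}
H\le\frac1{\tau-a}+\frac{C(b-a)}{D(\tau-a)}\quad\text{on }Q_{D/2}.
\end{equation}

By (\ref{eq:ddot}), this applies to $H=\ddot w/n$. Letting $D\to\infty$ and then $a\to0$ gives $\ddot w\le n/\tau$. So $w_\tau(x)-n(\tau\log\tau-\tau)$ is concave in $\tau$ for almost every $x$. Since $w_\tau\to v$ in $L^1$, we get
\begin{equation}\label{eq:wconcave}
w_\tau-\tau\dot w_\tau+n\tau\ge v\ \text{ off }Y_\tau,\qquad w_{\e t}\ge(1-\e)v+\e w_t+n\e t\log\e .
\end{equation}
These inequalities hold almost everywhere at first, and then everywhere, because a quasi-psh function is the limit of its means over small balls.

The left side of the first inequality is continuous on $Q_D$. By Dini's theorem it is at least $v_j-1$ on $Q_D$ for some $j=j(D)$. This is (\ref{eq:weak}) for $w$. The computation of Subsection \ref{sub:lower}, with $w$ in place of $u^j$, then gives (\ref{eq:riccati}) on $Q_D$, with $C_1$ and the bound for $\xi$ independent of $D$. We apply (\ref{eq:local}) to $H-C_1$ and let $D\to\infty$. This proves the following.

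\begin{prop}\label{prop:wlower}
For compact $I\subset(0,T')$, Proposition \ref{prop:lower} holds with $w$ in place of $u$.
\end{prop}

To finish, we compare $w$ with a convex combination, a device taken from \cite{GZ}. Fix $t\in(0,T')$ and a barrier $\psi$ at time $t$. Say $\omega_t+\ddb\psi\ge c\,\omega_X$ and $e^{(\psi-v)/t'}\in L^1$, where $0<t'<t$. By Proposition \ref{prop:wlower}, we may assume $\psi\le w_t$. Fix $0<\e<1$. For $\sigma\in[0,t]$, put
$$\tau=(1-\e)\sigma+\e t\in I:=[\e t,t],\qquad z_\tau=(1-\e)u_\sigma+\e\psi .$$
Since $\omega_\tau=(1-\e)\omega_\sigma+\e\omega_t$, we have $\omega_\tau+\ddb z_\tau\ge\e c\,\omega_X$. For $\sigma>0$, the function $z_\tau$ is smooth off a proper analytic set. Convexity of the exponential and (\ref{eq:lc}) give
$$\int_Xe^{(z_\tau-v)/(\tau-\e(t-t'))}\Omega\le\int_Xe^{(u_\sigma-v)/\sigma}\Omega+\int_Xe^{(\psi-v)/t'}\Omega\le C .$$
By Proposition \ref{prop:wlower}, $z\le w+C_\e$ on $X\times(\e t,t]$, for some $C_\e>0$.

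Let $Y=Y_I\cup Z(\psi)$. For small $\delta>0$, put
$$\hat z=z+\delta\rho_Y+n\e t\log\e+n(\tau-\e t)\log(1-\e).$$
Then $\hat z\le w$ at $\tau=\e t$ by (\ref{eq:wconcave}), and also wherever $\rho_Y\le-C_\e/\delta$. Define $\hat z^j$ in the same way, with $u^j$ in place of $u$. When $\delta$ and $\e_j$ are small compared with $\e c$, we have off $Y$
$$\omega_\tau+\ddb\hat z^j\ge(1-\e)(\omega_\sigma+\e_j\omega_X+\ddb u^j_\sigma),\qquad
\p_\tau\hat z^j=\dot u^j_\sigma+n\log(1-\e).$$
So $\hat z^j$ is a smooth subsolution of (\ref{eq:skrf}) off $Y$. On the compact set $\{\rho_Y\ge-C_\e/\delta\}\times I$, the maximum of $\hat z^j-w$ is therefore attained where $\tau=\e t$ or $\rho_Y=-C_\e/\delta$. By Dini's theorem, the limit of these maxima as $j\to\infty$ is at most $0$.

Hence $\hat z\le w$. Taking $\tau=\sigma=t$ and letting $\delta\to0$, we get almost everywhere
$$(1-\e)u_t+\e\psi+nt\big(\e\log\e+(1-\e)\log(1-\e)\big)\le w_t .$$
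Letting $\e\to0$ gives $u_t\le w_t$. So $w=u$, and the proof of Theorem \ref{th:main} is complete.

\begin{thebibliography}{99}

\bibitem{Ba} R. Bamler, Entropy and heat kernel bounds on a Ricci flow background. arXiv:2008.07093.

\bibitem{BD} R. Berman, J.-P. Demailly, Regularity of plurisubharmonic upper envelopes in big cohomology classes. In: Perspectives in analysis, geometry, and topology, Progr. Math. 296, 2012.

\bibitem{BK} Z. B\l ocki, S. Ko\l odziej, On regularization of plurisubharmonic functions on manifolds. Proc. Amer. Math. Soc. 135 (2007).

\bibitem{BG} S. Boucksom, V. Guedj, Regularizing properties of the K\"ahler-Ricci flow. In: An introduction to the K\"ahler-Ricci flow, Lecture Notes in Math. 2086, 2013.

\bibitem{Ch} B.-L. Chen, Strong uniqueness of the Ricci flow. J. Differential Geom. 82 (2009).

\bibitem{CTZ} X. Chen, G. Tian, Z. Zhang, On the weak K\"ahler-Ricci flow. Trans. Amer. Math. Soc. 363 (2011).

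\bibitem{Da} Q.-T. Dang, Singularities of the Chern-Ricci flow. arXiv:2305.16461.

\bibitem{DX} T. Darvas, M. Xia, The volume of pseudoeffective line bundles and partial equilibrium. Geom. Topol. 28 (2024).

\bibitem{De} J.-P. Demailly, Regularization of closed positive currents and intersection theory. J. Algebraic Geom. 1 (1992).

\bibitem{DPS} J.-P. Demailly, T. Peternell, M. Schneider, Pseudo-effective line bundles on compact K\"ahler manifolds. Internat. J. Math. 12 (2001); arXiv:math/0006205.

\bibitem{DGL1} E. Di Nezza, V. Guedj, C. H. Lu, K\"ahler-Ricci flow: from divisors to cusps. arXiv:2606.15816.

\bibitem{DGL2} E. Di Nezza, V. Guedj, C. H. Lu, Geometric smoothing by the K\"ahler-Ricci flow. arXiv:2607.08325.

\bibitem{DL} E. Di Nezza, C. H. Lu, Uniqueness and short time regularity of the weak K\"ahler-Ricci flow. Adv. Math. 305 (2017).

\bibitem{Ga} S. Ganguly, Steinness and complete expanding K\"ahler-Ricci solitons. arXiv:2611.25227.

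\bibitem{GT} G. Giesen, P. Topping, Existence of Ricci flows of incomplete surfaces. Comm. Partial Differential Equations 36 (2011).

\bibitem{GZ} V. Guedj, A. Zeriahi, Regularizing properties of the twisted K\"ahler-Ricci flow. J. Reine Angew. Math. 729 (2017); arXiv:1306.4089.

\bibitem{HP} S. Huang, Z. Peng, Strong uniqueness for instantaneously complete Chern-Ricci flow. arXiv:2610.08233.

\bibitem{Ko} S. Ko\l odziej, The complex Monge-Amp\`ere equation. Acta Math. 180 (1998).

\bibitem{Pe} G. Perelman, The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159.

\bibitem{Q} X. Qin, Failure of the local decay formula for Arnold multiplicities under twisted K\"ahler-Ricci flow. arXiv:2608.30302.

\bibitem{ST} J. Song, G. Tian, The K\"ahler-Ricci flow through singularities. Invent. Math. 207 (2017).

\bibitem{TZ} G. Tian, Z. Zhang, On the K\"ahler-Ricci flow on projective manifolds of general type. Chinese Ann. Math. Ser. B 27 (2006).

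\bibitem{To} T. D. T\^o, Regularizing properties of complex Monge-Amp\`ere flows. arXiv:1604.06261.

\bibitem{Top} P. Topping, Uniqueness of instantaneously complete Ricci flows. Geom. Topol. 19 (2015).

\bibitem{Zq} Q. S. Zhang, Some gradient estimates for the heat equation on domains and for an equation by Perelman. Int. Math. Res. Not. (2006).

\bibitem{Z} Z. Zhang, K\"ahler-Ricci flow with degenerate initial class. arXiv:0909.5446.

\end{thebibliography}

\end{document}
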